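\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\sd{\mathfrak d}\def\sm{\mathfrak m}\def\sg{\mathsf s}\def\bD{\mathbf D}
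\def\eps{\varepsilon}
\allowdisplaybreaks

\title[The index shift between Neumann and Dirichlet eigenvalues]{The index shift between Neumann and Dirichlet Laplacian eigenvalues on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rohleder proved that on a simply connected planar domain the $(k+2)$-nd Neumann eigenvalue of the Laplacian does not exceed the $k$-th Dirichlet eigenvalue. We show that the index shift in fact grows with $k$, uniformly in the domain and without geometric or topological assumptions: in any dimension $d\ge2$ it is at least $c_dk^{1-1/d}$. The exponent is optimal, and the result confirms a conjecture of Freitas and Gama. We also prove Filonov's conjecture that the shift is exponentially large in $d$. As a consequence, the Levine--Weinberger inequality $\mu_{k+d}<\lambda_k$ holds without convexity for all but finitely many pairs $(d,k)$.
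\end{abstract}

\maketitle

\section{Introduction}

On a bounded Euclidean domain, more than $k$ eigenvalues of the Neumann Laplacian lie below the $k$-th eigenvalue of the Dirichlet Laplacian. In this article we ask how large a surplus can be guaranteed if nothing is known about the shape of the domain.

Throughout, $\Omega\subset\R^d$, $d\ge2$, is a bounded domain for which $H^1(\Omega)$ is compactly embedded in $L^2(\Omega)$; every bounded Lipschitz domain qualifies. We write
\begin{align*}
 0=\mu_1<\mu_2\le\mu_3\le\dots\qquad\text{and}\qquad 0<\lambda_1<\lambda_2\le\lambda_3\le\dots
\end{align*}
for the Neumann and Dirichlet eigenvalues, repeated according to multiplicity. By the work of Friedlander \cite{F91} and Filonov \cite{F05}, one always has
\begin{align}\label{eq:FF}
 \mu_{k+1}<\lambda_k,\quad k\in\N.
\end{align}
For convex domains, Payne \cite{P55} ($d=2$) and Levine and Weinberger \cite{LW86} obtained
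\begin{align}\label{eq:LW}
 \mu_{k+d}\le\lambda_k,\quad k\in\N,
\end{align}
and convexity is conjectured to be unnecessary \cite[Conjecture 3.2.42]{LMP}. Rohleder \cite{R23} proved \eqref{eq:LW} for simply connected planar Lipschitz domains and later showed that it is strict there \cite{R26}. Without topological assumptions, $\mu_3<\lambda_1$ is due to Tang and Zhang \cite{TZ26} for planar Lipschitz domains and to Filonov \cite{F26b} for $d\ge3$.

Two-term Weyl asymptotics suggest a shift of order $k^{1-1/d}$. Freitas and Gama \cite{FG} established such a shift under a non-periodicity condition, for $k$ beyond a threshold depending on $\Omega$. From an estimate of Safarov and Filonov \cite{SF10} they also derived a shift $\lfloor C_\Omega k^{1-3/d}\rfloor$ for Lipschitz domains with $d\ge4$. They conjectured that a shift of order $k^{1-1/d}$ is valid for all $k$ with a constant independent of the domain \cite[Conjecture 1]{FG}. Concerning the dependence on the dimension, Filonov \cite{F26a} found a shift of at least $C(e/2)^d$ if $k=1$ or $\Omega$ is convex, and conjectured exponential growth for all $k$ and all domains \cite[Conjecture 1.5]{F26a}.

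We prove the latter two conjectures. Theorem \ref{thm:main} states that
\begin{align}\label{eq:goal}
 \mu_{k+\lceil c_dk^{1-1/d}\rceil}<\lambda_k,\quad k\in\N,
\end{align}
where $c_d>0$ depends only on $d$. In the plane this is a shift of order $\sqrt k$ on domains of any connectivity. Theorem \ref{thm:high} states that for each $b\in(1,e/2)$ and all $d\ge d_0(b)$,
\begin{align*}
 \mu_{k+\lceil b^d\rceil}<\lambda_k,\quad k\in\N.
\end{align*}
Together they give \eqref{eq:LW}, with strict inequality and on all domains, outside a finite set of pairs $(d,k)$. Our constants are not explicit, and we do not settle \eqref{eq:LW} for the remaining pairs.

As in \cite{F05,SF10}, the proofs count solutions of $-\Delta u=\lambda u$ with $\int_\Omega(|\nabla u|^2-\lambda|u|^2)<0$. For \eqref{eq:goal} we go beyond superpositions of plane waves and use waves emitted by sources in the complement of $\Omega$, coupled to the wave in such a way that the trace of this form can be computed. We show that the shift dominates the perimeter of $\Omega$ measured at the scale of one wavelength. For a hypothetical sequence of counterexamples, we prove that this perimeter can be carried neither by very small holes (Section \ref{sec:small}), nor by structures which scatter plane waves (Section \ref{sec:trace}), nor by finer structures (Section \ref{sec:fine}). The eigenvalue inequalities are derived in Section \ref{sec:main}.

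\section{Preliminaries}\label{sec:prel}

For $\lambda>0$ we define
\begin{align*}
 n(\lambda)&=\#\{k:\mu_k<\lambda\}-\#\{k:\lambda_k\le\lambda\},\\
 P(\lambda)&=\lambda^d\big|\{(x,y):x\notin\Omega,\ y\in\Omega,\ |x-y|<\lambda^{-1/2}\}\big|.
\end{align*}
By scaling it suffices to study $n=n(1)$ and $P=P(1)$. Let $L=-\Delta-1$ and
\begin{align*}
 q(u,v)=\int_\Omega(\nabla u\cdot\nabla\bar v-u\bar v),\qquad q(u)=q(u,u).
\end{align*}
The first lemma is the argument of \cite{F05}.

\begin{lemma}\label{lem:index}
We have $n\ge1$, and $\cS=\{u\in H^1(\Omega):Lu=0\}$ has a closed subspace $\cS_+$ of codimension at most $n$ on which $q\ge0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:FF} and $\mu_1=0$. Let $q$ be negative definite on $\cS_-\subset\cS$. Let $\mathcal D$ be spanned by the Dirichlet eigenfunctions with $\lambda_k\le1$, and $\mathcal N$ by the Neumann eigenfunctions with $\mu_k=1$. These three spaces are mutually $q$-orthogonal, so $q\le0$ on their sum. The sum is direct, since an element of $\mathcal D\cap\mathcal N$, extended by zero, solves $Lu=0$ in $\R^d$ and hence vanishes. By the min-max principle, $\dim\cS_-\le n$. Now take for $\cS_+$ the non-negative spectral subspace of the operator representing $q$ in $\cS$.
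\end{proof}

We write $\|\cdot\|$ for $L^2$-norms and operator norms, $\langle x\rangle=1+|x|$, $D=-i\nabla$, and $\hat f(\eta)=\int fe^{-i\eta\cdot x}dx$. Let $\chi=1_\Omega$. For $\nu\in\Z^d$ let $Q_\nu=\nu+[0,1)^d$, and let $P_\nu$ be the contribution of $x\in Q_\nu$ to $P$. We use the weight
\begin{align*}
 \beta(x)=\sum_\nu P_\nu\langle x-\nu\rangle^{-d-1},\qquad\|u\|_\beta=\|\beta^{1/2}u\|,\qquad\|u\|_{1/\beta}=\|\beta^{-1/2}u\|.
\end{align*}
It satisfies $\beta\le C$, $\int\beta\le CP$ and $\beta(x)\le\langle x-y\rangle^{d+1}\beta(y)$. Fix a strictly positive Schwartz function $\Phi$ with $\int\Phi=1$ and $\supp\hat\Phi\subset B(0,1)$, and let $\rho=\Phi*\chi$ be the local density of $\Omega$. Since $1-\rho=\Phi*(1-\chi)$,
\begin{align}
 &|B(x,R)\setminus\Omega|\le C_R(1-\rho(x))\quad\text{for all }R,\label{eq:thin}\\
 &|B(x,R)\setminus\Omega|\ge1/R\quad\text{if }\rho(x)\le1-\delta\text{ and }R\ge R(\delta).\label{eq:thick}
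\end{align}

\begin{lemma}\label{lem:geom}
Let $\Psi$ be a Schwartz function with $\int\Psi=0$, and let $0<r\le1$. Then
\begin{align*}
 |\Psi*\chi|+\rho(1-\rho)\le C_\Psi\beta,\qquad\int_{Q_\nu}|\chi-\rho|\le C\beta(\nu),\qquad\int_{|\eta|<r}|\eta|^2|\hat\chi|^2\le CrP.
\end{align*}
\end{lemma}

\begin{proof}
For $R\ge1$, each ball $B\subset B(x,2R)$ of diameter one satisfies $|B\cap\Omega||B\setminus\Omega|\le CR^{d+1}\beta(x)$. If the right-hand side is small, then by continuity these balls are either all almost full or all almost empty. Hence, if $\iota\in\{0,1\}$ is the prevailing value of $\chi$ on $B(x,1/2)$,
\begin{align*}
 \int_{B(x,R)}|\chi-\iota|\le CR^{2d+1}\beta(x).
\end{align*}
If it is not small, the same bound is trivial. This gives the first two estimates. The function $h\mapsto\int|\chi(\cdot+h)-\chi|=\|\chi(\cdot+h)-\chi\|^2$ is subadditive and has integral $2P$ over the unit ball, so it is at most $C\langle h\rangle P$. The last estimate follows from Plancherel's theorem with $|h|=1/r$.
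\end{proof}

Fix $\varphi\in C_0^\infty(B(0,3))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,2)$. A bounded function is called {\em band-limited} if its Fourier transform is supported in $B(0,3)$. Such a function is reproduced by convolution with a fixed Schwartz function, so that
\begin{align}\label{eq:Bernstein}
 \sum_\nu\beta(\nu)\sup_{Q_\nu}\big(|u|^2+|\nabla u|^2\big)\le C\|u\|_\beta^2.
\end{align}

\begin{lemma}\label{lem:form}
Let $u,v_0$ be band-limited, $v_1\in H^1(\R^d)$, $v=v_0+v_1$ and $|\xi|=1$. Then $q(u,v)=\int\rho\,Lu\,\bar v+q_0(u,v)$, where
\begin{align*}
 q_0(u,v)=\int(\chi-\rho)(\nabla u\cdot\nabla\bar v-u\bar v)-\int(\nabla\rho\cdot\nabla u)\bar v.
\end{align*}
Moreover,
\begin{gather}
 |q_0(u,v)|\le C\|u\|_\beta\big(\|v_0\|_\beta+\|v_1\|_{H^1}\big),\qquad|\Real q_0(u,u)|\le C\|(D-\xi)u\|_\beta\|u\|_\beta,\notag\\
 |q(v)|\le C\big(\|v_0\|_\beta^2+\|Lv_0\|_{1/\beta}^2+\|v_1\|_{H^1}^2\big).\label{eq:qbound}
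\end{gather}
\end{lemma}

\begin{proof}
The identity is an integration by parts. The bounds follow from Lemma \ref{lem:geom} and \eqref{eq:Bernstein}. For the second one, note that $|\nabla u|^2-|u|^2$ and $\Real(\bar u\nabla u)$ vanish if $\nabla u$ is replaced by $i\xi u$.
\end{proof}

Let $S$ be the unit sphere with normalized measure $d\omega$, and $\cE g(x)=\int_Sg(\omega)e^{i\omega\cdot x}d\omega$. The free resolvents $\cR^\pm=(L\mp i0)^{-1}$ satisfy $(\cR^+-\cR^-)\sigma=i\kappa_d\,\cE\hat\sigma$ with a constant $\kappa_d>0$. For $m\in C_0^\infty(\R^d)$ put $\cR_m=m(D)\cR^+$, so that $L\cR_m=m(D)$. Convolution operators are identified with their kernels.

We need Matsaev's weak type theorem, see \cite[Chapter III]{GK} or \cite{Ra02}: if $A$ is a trace class operator in $L^2(\R^d)$, then the operator with kernel $1_{\{x_1>y_1\}}A(x,y)$ has singular values $s_l\le C\|A\|_{\mathfrak S_1}/l$.

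\begin{lemma}\label{lem:res}
The kernel of $\cR_m$ and its derivatives are bounded, and they decrease rapidly outside any conic neighborhood of $S\cap\supp m$. Moreover, $\cR_m=A_m+B_m$, where $B_m$ has a bounded, rapidly decreasing kernel, and for integrable $V\ge0$,
\begin{align}\label{eq:weak}
 s_l\big(\beta^{1/2}A_mV^{1/2}\big)\le C_d\,l^{-1}\|m\|_{L^1(S)}\Big(P\int V\Big)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
If $m$ vanishes near $S$, the kernel is a Schwartz function. By a fixed partition of unity we may thus assume that $m$ is supported where $\eta_1>0$ and $|\eta'|<1$, in suitable coordinates $\eta=(\eta_1,\eta')$. Substitute $\eta_1=(1-|\eta'|^2)^{1/2}+\tau$. For $f\in C_0^\infty(\R)$, the function $\int f(\tau)e^{i\tau x_1}(\tau-i0)^{-1}d\tau-2\pi if(0)1_{\{x_1>0\}}$ decreases rapidly. Together with integration by parts in $\eta'$ this gives the decomposition, with $A_m(x)=i\kappa_d1_{\{x_1>0\}}\cE m(x)$. The first claim follows by non-stationary phase. Convolution with $\cE m$ is an integral of rank one operators, and so Matsaev's theorem yields \eqref{eq:weak}.
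\end{proof}

A {\em family} is an object depending linearly and continuously on an element of a separable Hilbert space $\cX$. If $F$ is a sesquilinear expression in families, then $\E F$ denotes its trace, that is, its sum over an orthonormal basis of $\cX$. The trace over a closed subspace $\cY$ is $\E_\cY F$. Thus $\E=\E_\cY+\E_{\cY^\perp}$, the Cauchy--Schwarz inequality holds for $\E_\cY$, and $\E[u(x)\overline{u(y)}]$ is the kernel of $uu^*$. The operator norm of a family $u$ is written $\|u\|_{\rm op}$.

{\em From here to the end of Section \ref{sec:fine} we fix $d$ and assume that $\Omega=\Omega_j$ runs through a sequence of domains with}
\begin{align}\label{eq:H}
 n=o(P)\quad\text{as }j\to\infty.
\end{align}
In particular, $P\to\infty$. Constants never depend on $j$. The symbol $o$ refers to $j\to\infty$ with all other parameters fixed, and estimates are claimed for large $j$ only.

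\begin{lemma}\label{lem:remove}
Let $m\in C_0^\infty(\R^d)$, $0\le V\le C$ and $\int V\le CP$. Let $X$ be a family in $L^2(\R^d)$ with $\|X\|_{\rm op}=o(1)$ or $\E\|X\|^2=o(P)$. Then $\E_\cY\|\cR_mV^{1/2}X\|_\beta^2=o(P)$ for some $\cY$ of codimension $o(P)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:res}, for $0<\theta<1$ there is a subspace of $L^2(\R^d)$ of codimension at most $\lceil\theta P\rceil$ on which $\beta^{1/2}\cR_mV^{1/2}$ has norm at most $C/\theta$ and squared Hilbert--Schmidt norm at most $CP/\theta$. Let $\cY$ be its preimage under $X$, and let $\theta\to0$ slowly.
\end{proof}

\section{Small holes}\label{sec:small}

In this section we show that the region where $\Omega$ has almost full density contributes little to $P$.

\begin{proposition}\label{prop:small}
Under the assumption \eqref{eq:H},
\begin{align*}
 \lim_{\delta\to0}\limsup_{j\to\infty}\frac1P\sum_{\rho(\nu)>1-\delta}P_\nu=0.
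\end{align*}
\end{proposition}

The proof sends a narrow beam through the holes, and the next lemma controls its multiple scattering. By a cone we mean a closed circular cone $\cC$ with vertex $0$ and half-angle less than $\pi/2$. A bounded operator in $L^2(\R^d)$ is {\em causal} if it preserves $L^2(A)$ for each closed set $A$ with $A+\cC\subset A$. For operators, $\Imag T=(T-T^*)/2i$.

\begin{lemma}\label{lem:causal}
Let $K=\cR_m$, where $m$ is real, $m\ge0$ on $S$, and $S\cap\supp m$ lies in the interior of a cone $\cC$. Let $V\ge0$ be bounded and integrable, with $V_*=\sup_\nu\int_{Q_\nu}V>0$, and put $T_0=V^{1/2}KV^{1/2}$. Then the following hold, with constants independent of $V$.
\begin{enumerate}
\item[(i)] There is an operator $T$ with $\|T-T_0\|\le CV_*$ and $\Imag(T-T_0)\ge0$ such that, for $z\ne0$ with $\Imag z\ge0$, the inverse $\Theta_z=(z^{-1}-T)^{-1}$ exists, is causal, and satisfies $\|\Theta_z\|\Imag z\le|z|^2$.
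\item[(ii)] If $\Theta$ is causal, then for each $M$ the kernel of $KV^{1/2}\Theta V^{1/2}K$, and each of its derivatives, is bounded by
\begin{align*}
 C_MV_*\|\Theta\|\langle x-y\rangle^{2d+2}\langle\dist(x-y,\cC)\rangle^{-M}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernel $(1-1_\cC)K$ decreases rapidly. By Schur's test, the causal operator $T_1=V^{1/2}(1_\cC K)V^{1/2}$ therefore satisfies $\|T_1-T_0\|\le C_0V_*$. Put $T=T_1+i(C_0+1)V_*$. As $\Imag T_0\ge0$, we get $\Imag(z^{-1}-T)\le-|z|^{-2}\Imag z-V_*$. Hence $z^{-1}-T$ is invertible, with the stated bound, in $L^2(\R^d)$ and in each invariant subspace $L^2(A)$.

(ii) Let $\ell(x)=\langle\dist(x,\cC)\rangle$. Decomposing into cubes, we bound the kernel by
\begin{align*}
 CV_*\|\Theta\|\sum_{\nu,\nu'}\Lambda^{-M-2d-2},\qquad\Lambda=\ell(x-\nu)\ell(\nu-\nu')\ell(\nu'-y).
\end{align*}
Convexity of $\cC$ gives $\ell(x-y)\le\Lambda$. Projection onto the axis of $\cC$ gives $\langle x-\nu\rangle+\langle\nu'-y\rangle\le C\langle x-y\rangle\Lambda$. Thus the sum is at most $C\ell(x-y)^{-M}\langle x-y\rangle^{2d+2}$.
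\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Suppose the claim fails. Along a subsequence there are $\delta_j\to0$ such that the cubes with $\rho(\nu)>1-\delta_j$ carry a fixed fraction of $P$. Let $F$ be the part of $\R^d\setminus\Omega$ in these cubes, and $V=1_F$. By \eqref{eq:thin}, $|F\cap Q_\nu|$ is comparable to $P_\nu$ for each of them, and
\begin{align}\label{eq:F}
 cP\le|F|\le CP,\qquad V_*=o(1),\qquad\sup_{\R^d}|\Psi|*V+\sup_F|\Psi|*(1-\chi)=o(1)
\end{align}
for each fixed $\Psi\in L^1(\R^d)$. Let $\xi$ be a standard basis vector, $-1<t<0$ and $0<\eps<1/20$. In this proof $C$ and $O(\cdot)$ are independent of $t$ and $\eps$.

Put $b(\eta)=1+\xi\cdot\eta$. This symbol vanishes at $-\xi$, which suppresses back-scattering, as in Kerker's condition in optics. Choose smooth $\psi,\psi_0\ge0$ with $\psi+\psi_0\le1$ as follows: $\psi$ equals one on $B(\xi,\eps)$ and is supported in $B(\xi,\eps+\eps^2)$, while $\psi+\psi_0$ equals one on the two balls $B(\pm\xi,\eps+2\eps^2)$ and is supported in the balls $B(\pm\xi,\eps+3\eps^2)$. Let $\cC$ be the cone over $S\cap\overline{B(\xi,\eps+\eps^2)}$. Write $\varphi-\psi-\psi_0$ as a finite sum of smooth $\psi_\alpha\ge0$, $\alpha\ge1$, such that $S\cap\supp\psi_\alpha$ lies in the interior of a cone $\cC_\alpha$ which meets $\pm\cC$ only at $0$. The number $a=\frac12\kappa_d\int_Sb\psi$ is comparable to $\eps^{d-1}$, and
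\begin{align}\label{eq:leak}
 \|b\psi_0\|_{L^1(S)}\le C\eps a.
\end{align}

{\bf Step 1.} We construct the beam. Let $K=a^{-1}\cR_{b\psi}$. Then $G=\Imag K$ has the kernel $\int e^{i\omega\cdot x}d\pi(\omega)$, where $\pi$ is a probability measure on $S\cap B(\xi,2\eps)$. Thus $G=\cE_\pi\cE_\pi^*$ with $\cE_\pi g=\int ge^{i\omega\cdot x}d\pi$. Take $T_0,T,\Theta_z$ from Lemma \ref{lem:causal}, and set $N=(\Imag(T-T_0))^{1/2}$ and $\varpi(s)=6(s-1)(2-s)$. The operators
\begin{align*}
 \Theta^{(l)}=\int_1^2\varpi(s)s^l\,\Theta_{tas}\,ds,\quad l=0,1,2,
\end{align*}
are causal. Moving the contour to the lower semicircle, on which $|\varpi(s)|=6|\Imag s|$, we see that $\|\Theta^{(l)}\|\le Ca$. For $(g,g')\in\cX=L^2\big((1,2);L^2(\pi)\oplus L^2(\R^d)\big)$ define
\begin{align*}
 y_s=\Theta_{tas}\big(V\cE_\pi g(s)+Ng'(s)\big),\qquad u_s=\cE_\pi g(s)+KVy_s.
\end{align*}
For $l=0,1$ let $y^{(l)}$ and $u^{(l)}$ be the integrals of $y_s$ and $u_s$ against $\varpi(s)^{1/2}s^l\,ds$. For real $z$ we have $\Imag\Theta_z=\Theta_z(VGV+N^2)\Theta_z^*$. Multiplying out, we obtain
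\begin{align}\label{eq:cov}
 y^{(l)}y^{(l)*}=\Imag\Theta^{(2l)},\qquad u^{(l)}u^{(l')*}=G\int_1^2\varpi s^{l+l'}ds+\Imag\big(KV\Theta^{(l+l')}VK\big).
\end{align}
Write $u=u^{(0)}$ and $\tilde u=u^{(1)}$. By Lemma \ref{lem:causal} (ii) and $V_*=o(1)$, uniformly on $\R^d$,
\begin{align}\label{eq:point}
\begin{gathered}
 \E|u|^2+\E|\tilde u|^2\le C,\qquad\E[\tilde u\bar u]=\tfrac32+o(1),\\
 \E|(D-\xi)u|^2+\E|(D-\xi)\tilde u|^2\le C\eps^2.
\end{gathered}
\end{align}
Let $h=tV\tilde u$. From $Vu_s=(tas)^{-1}y_s-(T-T_0)y_s-Ng'(s)$ it follows that $ah=y^{(0)}-y'$ with $\|y'\|_{\rm op}=o(1)$. Therefore
\begin{align}\label{eq:h}
 \|h\|_{\rm op}^2\le C/a,\qquad\E\|h\|^2\le Ct^2P,\qquad L(u-KVy')=(b\psi)(D)h.
\end{align}

{\bf Step 2.} We correct the beam to an exact solution. Let $W=W_0+W_1$, where
\begin{align*}
 W_0=u-KVy'+\sum_{\alpha\ge0}\cR_{b\psi_\alpha}h,\qquad W_1=(1-\varphi)(D)L^{-1}b(D)h.
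\end{align*}
Then $LW_0=(b\varphi)(D)h$ and $LW=b(D)h$, which vanishes in $\Omega$. Since $h=Vh$, we have $|\Psi*h|^2\le(|\Psi|*V)(|\Psi|*|h|^2)$. Here $|\Psi|*V\le C\beta$ for Schwartz functions $\Psi$. Smooth symbols of order $-1$ have integrable kernels, to which \eqref{eq:F} applies. Hence
\begin{align}\label{eq:W1}
 \|LW_0\|_{1/\beta}+\|W_1\|_{H^1}\le C\|h\|,\qquad\|W_1\|\le o(1)\|h\|.
\end{align}
We claim that there is a subspace $\cY$ of codimension at most $2\eps aP$ such that
\begin{align}\label{eq:close}
 q(W)\ge0\text{ on }\cY\qquad\text{and}\qquad\E_\cY\|W_0-u\|_\beta^2\le C\eps P.
\end{align}
The first property costs $n=o(P)$ dimensions, and Lemma \ref{lem:remove} disposes of $KVy'$. For $\alpha=0$ we have $\E\|B_{b\psi_0}h\|^2=o(P)$ as in \eqref{eq:W1}. By \eqref{eq:weak}, \eqref{eq:leak} and \eqref{eq:h}, after imposing $r=\lceil\eps aP\rceil$ conditions,
\begin{align*}
 \E_\cY\|A_{b\psi_0}h\|_\beta^2\le\frac Ca\sum_{l>r}\frac{(\eps aP)^2}{l^2}\le C\eps P.
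\end{align*}
For $\alpha\ge1$ apply Lemma \ref{lem:causal} to $K_\alpha=\cR_{b\psi_\alpha}$, $\cC_\alpha$, the weight $\beta$ and $z=i$, and call the resulting operators $T_0^\alpha,T^\alpha,\Theta^\alpha$. Put
\begin{align*}
 X=\Theta^\alpha\beta^{1/2}K_\alpha h,\qquad w=K_\alpha(h+\beta^{1/2}X).
\end{align*}
Then $\beta^{1/2}w=-(i+T^\alpha-T^\alpha_0)X$. Hence $\|w\|_\beta\le C_\eps\|X\|$, and $\Imag K_\alpha\ge0$ gives
\begin{align*}
 0\le\Imag(w,h+\beta^{1/2}X)\le\Imag(w,h)-\|X\|^2.
\end{align*}
By Lemma \ref{lem:causal} (ii) and \eqref{eq:cov}, the kernel of $h\mapsto w$ decays away from $\cC_\alpha$ and that of $\tilde u\tilde u^*$ away from $\pm\cC$. Their product decreases rapidly, and so
\begin{align*}
 \E\|X\|^2\le|\E(w,h)|\le C_\eps\iint V(x)V(y)\langle x-y\rangle^{-d-1}dx\,dy=o(P).
\end{align*}
As $K_\alpha h=w-K_\alpha\beta^{1/2}X$, Lemma \ref{lem:remove} completes the proof of \eqref{eq:close}.

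{\bf Step 3.} We compute the trace. By Lemma \ref{lem:form},
\begin{align*}
 q(W)=\Real\Big(q_0(W_0,W_0)+\int\rho\,LW_0\,\overline{(W_0+2W_1)}+2q_0(W_0,W_1)\Big)+q(W_1).
\end{align*}
Using the bounds of that lemma and \eqref{eq:point}--\eqref{eq:close}, we obtain
\begin{align}\label{eq:Gamma}
 0\le\Real\E_\cY\Gamma_\xi+C(t^2+\sqrt\eps)P,\qquad\Gamma_\xi=\int h\,\overline{(b\varphi)(D)(\rho u)}+2q_0(u,W_1).
\end{align}
Here $\E_\cY$ may be replaced by $\E$, since $|\Gamma_\xi|\le C\|u\|_\beta\|h\|$ and $\E_{\cY^\perp}\|h\|^2\le C\eps P$.

In the first term of $\Gamma_\xi$, by \eqref{eq:F}, replacing $\rho$ by $1$ changes the trace by $o(P)$. Since $(b\varphi)(D)u=2u+\xi\cdot(D-\xi)u$, this trace is $3t|F|+O(\eps P)$. By \eqref{eq:point} and \eqref{eq:W1}, the trace of the second term is
\begin{align*}
 2t\,\E\int(\chi-\rho)u\,\overline{M_\xi(D)(V\tilde u)}+O(\eps P),\qquad M_\xi(\eta)=\frac{(1-\varphi(\eta))\,b(\eta)\,\xi\cdot\eta}{|\eta|^2-1}.
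\end{align*}
The symbol $M_\xi$ is smooth of order zero, so its kernel multiplied by $|x|$ is integrable. Also $\E|\tilde u(x)-\tilde u(y)|^2\le C|x-y|^2$. By \eqref{eq:F}, $\||\Psi|*V\|^2=o(P)$ for integrable $\Psi$. Thus $M_\xi(D)(V\tilde u)$ may be replaced by $\tilde uM_\xi(D)V$, and
\begin{align*}
 \E\Gamma_\xi=3t|F|+3t\int(\chi-\rho)\overline{M_\xi(D)V}+O(\eps P).
\end{align*}
Now we sum over the $d$ basis vectors $\xi$. The symbol $\sum_\xi M_\xi-1$ has order $-1$, and $\int(\chi-\rho)V=-|F|+o(P)$. Therefore \eqref{eq:Gamma} gives
\begin{align*}
 0\le3(d-1)t|F|+C(t^2+\sqrt\eps)P.
\end{align*}
As $d\ge2$, $t<0$ and $|F|\ge cP$, this is false if first $|t|$ and then $\eps$ are chosen small.
\end{proof}

\section{A trace formula and the absence of scattering}\label{sec:trace}

We have $q(e^{i\omega\cdot x},e^{i\omega'\cdot x})=(\omega\cdot\omega'-1)\hat\chi(\omega'-\omega)$ for $\omega,\omega'\in S$. The aim of this section is to show that these interactions are negligible.

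\begin{proposition}\label{prop:mid}
Under the assumption \eqref{eq:H}, $\int_U|\hat\chi|^2=o(P)$ for each compact set $U\subset\{0<|\eta|<2\}$.
\end{proposition}

We compute a trace of $q$ twice, regarding two different coordinates as time, and compare the results. Fix orthonormal vectors $e,e'$. Write $x=(t,y)$ with $t=x\cdot e$, and $\sg(\omega)=\sgn(\omega\cdot e)$. The corresponding objects formed with $e'$ carry a prime. Let $N$ be a large even integer and $M$ a large integer, both depending only on $d$, and put
\begin{align*}
 \Pi(\eta)=(\eta\cdot e)^N(\eta\cdot e')^N,\qquad|a|_M=\|a\|_{C^M(\overline{B(0,3)})}.
\end{align*}

\begin{lemma}\label{lem:source}
Let $a\in C^\infty(\R^d)$ and $R,\theta>0$. There is a constant $C$ such that for each measurable $F\subset B(0,R)$ with $|F|\ge1/R$ there is $\sigma\in L^2(F)$ with $\|\sigma\|\le C$ and $\hat\sigma=\Pi\tilde a$, where $\tilde a$ is smooth and $|\tilde a-a|_M\le\theta$.
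\end{lemma}

\begin{proof}
Use coordinates in which $e,e'$ are basis vectors. For small $\ell>0$, some cube of side $\ell$, with center $x_0$, contains a part of $F$ of measure at least $c\ell^d$. The functions $ae^{i\eta\cdot x_0}$, $|x_0|\le R+1$, can be approximated in $|\cdot|_M$ by polynomials of bounded degree with bounded coefficients. It thus suffices to realize $\tilde a=\eta^\alpha e^{-i\eta\cdot x_0}+O(\ell)$ for a given multi-index $\alpha$.

If $F'$ is a subset of the cube and $v$ is a basis vector, then the Cauchy--Schwarz inequality gives $\int_{-\ell}^\ell|F'\cap(F'-sv)|\,ds\ge\ell^{1-d}|F'|^2$. Hence there is $s\in(0,\ell]$ such that $s$ and $|F'\cap(F'-sv)|$ are bounded below in terms of $\ell$ and $|F'|$. We apply this once for each linear factor $\eta\cdot v_l$ of the monomial $\Pi(\eta)\eta^\alpha$. This yields steps $s_l$ and a subset $F''$ of the cube, with $s_l$ and $|F''|$ bounded below, such that the translate of $F''$ by any sum of distinct $s_lv_l$ lies in $F$. The iterated difference $\sigma$ defined by
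\begin{align*}
 \hat\sigma(\eta)=\frac{\widehat{1_{F''}}(\eta)}{|F''|}\prod_l\frac{1-e^{-is_l\eta\cdot v_l}}{is_l}
\end{align*}
has the required properties.
\end{proof}

Let $\cR=\frac12(\cR^++\cR^-)$ and $\bD u=(\nabla u,u)$. Let $[\cdot,\cdot]$ be the Hermitian form on $\C^{d+1}$ for which $q(u)=\int_\Omega[\bD u,\bD u]$. With a source $\sigma$ we associate
\begin{align}\label{eq:Hw}
 \gamma=i\kappa_d\hat\sigma|_S,\qquad H=\bD\cE(\sg\gamma),\qquad w=\bD\cR\sigma-\tfrac12\sgn(t)H.
\end{align}
Then
\begin{align}\label{eq:local}
 q(\cR\sigma)-\tfrac14q(\cE(\sg\gamma))=\int_\Omega\big(\sgn(t)\Real[H,w]+[w,w]\big).
\end{align}

\begin{lemma}\label{lem:decay}
If $N,M$ are large enough and $\hat\sigma=\varphi\Pi a$, then
\begin{align*}
 |H(x)|+|\cE\gamma(x)|\le C|a|_M\langle t\rangle^d\langle y\rangle^{-d},\qquad|w(x)|\le C|a|_M\langle x\rangle^{-2d-2}.
\end{align*}
\end{lemma}

\begin{proof}
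Let $(\tau,\upsilon)$ be dual to $(t,y)$ and $\kappa=|1-|\upsilon|^2|^{1/2}$. On $S$ we have $\tau=\pm\kappa$ and $d\omega=c\,d\upsilon/\kappa$, and $\gamma$ contains the factor $\kappa^N$. Integrating by parts $d$ times in $\upsilon$ gives the first bound.

For the second bound it suffices to treat the last component of $w$, as the others arise from $\nabla\sigma$. Let $\hat\sigma_0=\hat\sigma/\tau^N$. The polynomial $\tau^N-(1-|\upsilon|^2)^{N/2}$ is divisible by $|\eta|^2-1$. Hence, up to a Schwartz function, the Fourier transform in $y$ of this component is $\pm\kappa^N\int\mathcal K\,\tilde\sigma_0(s,\upsilon)\,ds$, where $\tilde\sigma_0$ is the Fourier transform of $\sigma_0$ in $y$ and
\begin{align*}
 \mathcal K=\frac{e^{-\kappa|t-s|}}{2\kappa}\ \text{ if }|\upsilon|>1,\qquad\mathcal K=\big(\sgn t-\sgn(t-s)\big)\frac{\sin\kappa(t-s)}{2\kappa}\ \text{ if }|\upsilon|<1.
\end{align*}
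The second kernel vanishes unless $|t|\le|s|$, and for the first we use $r^le^{-\kappa r}\le C_l\kappa^{-l}$. Thus each derivative in $\upsilon$ and each power of $\langle t\rangle$ costs at most $\kappa^{-2}$ and a power of $\langle s\rangle$. These losses are absorbed by $\kappa^N$ and the decay of $\tilde\sigma_0$. Integration by parts in $\upsilon$ finishes the proof.
\end{proof}

Define a Hermitian form on $L^2(S)$ by $\sd(\gamma)=q(\cE(\sg\gamma))-q(\cE(\sg'\gamma))$. Subtracting \eqref{eq:local} for $e$ and $e'$, for a translate of $\Omega$, we get from Lemma \ref{lem:decay}
\begin{align}\label{eq:dbound}
 |\sd(\Pi ae^{-i\omega\cdot x})|\le C|a|_M^2,\quad x\in\R^d.
\end{align}

Let $a,\delta,\theta$ be given and $\rho(\nu)\le1-\delta$. By \eqref{eq:thick} and Lemma \ref{lem:source} there is $\sigma\in L^2(B(\nu,R)\setminus\Omega)$ with $\|\sigma\|\le C$, $\hat\sigma=\Pi\tilde ae^{-i\eta\cdot\nu}$ and $|\tilde a-a|_M\le\theta$. We call $P_\nu^{1/2}\sigma$ an {\em $(a,\delta,\theta)$-source at $\nu$}. Only the finitely many $\nu$ with $P_\nu>0$ are considered. Fix polynomials $a^{(l)}$ such that the functions $\Pi a^{(l)}$ are dense in $L^2(S)$. On $\Omega_j$ we use the following finite collection of sources.
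\begin{itemize}
\item Level $0$ consists of $(a,\delta,\theta)$-sources, for one fixed triple, at an arbitrary set of points $\nu$ with $\rho(\nu)\le1-\delta$.
\item For $1\le l\le j$, level $l$ consists of $(a^{(l)},\frac1{l+1},\frac1l)$-sources at all $\nu$ with $\rho(\nu)\le1-\frac1{l+1}$, multiplied by a number $\eps_l>0$ independent of $j$.
\end{itemize}
We enumerate them as $\sigma_1,\dots,\sigma_m$, with positions $x_k=(t_k,y_k)$ and $t_1\le\dots\le t_m$. Define $\gamma_k,H_k,w_k$ by \eqref{eq:Hw} with $\sgn(t-t_k)$ in place of $\sgn t$, and write $\hat\sigma_k=\Pi a_ke^{-i\eta\cdot x_k}$. If $\sigma_k$ has level $l$, put $p_k=4^{-l}P_{x_k}$, so that $\sum p_k\le2P$. The kernel of $\bD(1-\varphi)(D)L^{-1}$ is integrable and decreases rapidly. Hence, by Lemma \ref{lem:decay}, if the $\eps_l$ are small enough, then for both $e$ and $e'$,
\begin{align}\label{eq:sizes}
 |a_k|_M\le Cp_k^{1/2},\qquad\|\sigma_k\|_{L^2(Q_\nu)}+\|w_k\|_{L^2(Q_\nu)}\le Cp_k^{1/2}\langle\nu-x_k\rangle^{-2d-2}.
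\end{align}
The first bound in Lemma \ref{lem:decay} shows that, for $R\ge1$,
\begin{align}\label{eq:slab}
 \sum_{r:\,|t_r-t|\le R}|H_r(x)|\le CR^{d+1},\qquad\sum_{r:\,|t_r-t_k|\le R}|(\gamma_r,\gamma_k)|\le CR^{d+1}.
\end{align}

\begin{lemma}\label{lem:trace}
For such a collection of sources, $\sum_k\sd(\gamma_k)=o(P)$.
\end{lemma}

\begin{proof}
For $(g,f)\in\cX=L^2(S)\oplus\C^m$, the function $W=\cE g+\sum f_k\cR\sigma_k$ solves $LW=0$ in $\Omega$. Put
\begin{align*}
 g_k=\sg g+\frac12\sum_{r\le k}f_r\gamma_r-\frac12\sum_{r>k}f_r\gamma_r,\qquad g_k^\circ=\frac{g_{k-1}+g_k}2,\qquad\phi_k=(g_k^\circ,\gamma_k).
\end{align*}
With $k(x)=\#\{k:t_k<t\}$ we have, almost everywhere,
\begin{gather}
 \bD W=Y+\sum_kf_kw_k,\qquad\text{where }Y(x)=\big(\bD\cE(\sg g_{k(x)})\big)(x),\label{eq:split}\\
 g_{k(x)}-g_k^\circ=\sgn(t-t_k)\Big(\frac12f_k\gamma_k+\sum_rf_r\gamma_r\Big).\label{eq:between}
\end{gather}
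The last sum runs over certain $r\ne k$ with $t_r$ between $t_k$ and $t$. Since $\|g_k\|^2-\|g_{k-1}\|^2=2\Real(\phi_k\bar f_k)$, for $0<s\le1$ we can define
\begin{align*}
 \sm_s=\|f\|^2+s\big(\|g_0\|^2+\|g_m\|^2\big)+s^2\|\phi\|^2=2s\|g_0\|^2+\|f+s\phi\|^2.
\end{align*}
We take $\sm_s$ as the squared norm of $\cX$ and denote the corresponding trace by $\E$.

{\bf Step 1.} We prove that, uniformly in $s$,
\begin{align}\label{eq:trace}
 \E\,q(W)=\Sigma+O(sP),\qquad\Sigma=\sum_k\Big(q(\cR\sigma_k)-\frac14q(\cE(\sg\gamma_k))\Big).
\end{align}
Let $\zeta_k=f_k+s\phi_k$ and $b_k=(1+\frac s2\|\gamma_k\|^2)^{-1}$. Then
\begin{align*}
 f_k=b_k\big(\zeta_k-s(g_{k-1},\gamma_k)\big),\qquad g_k=A_kg_{k-1}+b_k\zeta_k\gamma_k,
\end{align*}
where $A_k=1-sb_k(\cdot,\gamma_k)\gamma_k$. Thus $\sqrt{2s}\,g_0,\zeta_1,\dots,\zeta_m$ are orthonormal coordinates on $\cX$. We have $A_k^2+2sb_k^2(\cdot,\gamma_k)\gamma_k=1$. Hence $A_k$ is a contraction and, by induction,
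\begin{align}\label{eq:white}
 g_kg_k^*=(2s)^{-1}I,\quad k=0,\dots,m.
\end{align}
It follows that $\E|f_k|^2=b_k$ and $\E[g_k\bar f_k]=-\E[g_{k-1}\bar f_k]=\frac12b_k\gamma_k$. For $r>k$ we get $\E[g_r\bar f_k]=A_r\E[g_{r-1}\bar f_k]$. Consequently,
\begin{align*}
 \E[g_k^\circ\bar f_k]=0,\qquad\big|\E[f_r\bar f_k]-\delta_{rk}\big|\le s\|\gamma_r\|\|\gamma_k\|.
\end{align*}
Now \eqref{eq:white} gives $\E[Y(x),Y(x)]=(2s)^{-1}\int_S(|\omega|^2-1)\,d\omega=0$, while \eqref{eq:between} and \eqref{eq:slab} give
\begin{align*}
 \E[Y(x)\bar f_k]=\tfrac12\sgn(t-t_k)H_k(x)+O\big(sp_k^{1/2}\langle x-x_k\rangle^{d+1}\big).
\end{align*}
Inserting \eqref{eq:split} into $q$ and using \eqref{eq:sizes} and \eqref{eq:local}, we arrive at \eqref{eq:trace}.

{\bf Step 2.} We show that for each $\vartheta>0$, all large $j$ and all subspaces $\cY$,
\begin{align}\label{eq:UI}
 |\E_\cY q(W)|\le C_{s,\vartheta}\dim\cY+\vartheta P.
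\end{align}
This is the purpose of the levels $l\ge1$. By \eqref{eq:sizes} and the Cauchy--Schwarz inequality, $\|\sum f_k\sigma_k\|_{1/\beta}+\|\sum f_kw_k\|\le C\|f\|$. Let $Y^0$ be the last component of $Y$. Then \eqref{eq:qbound}, with $v_0=\varphi(D)W$, yields
\begin{align*}
 |q(W)|\le C\|f\|^2+C\int\langle x\rangle^{-d-1}\sum_\nu P_\nu|Y^0(\nu+x)|^2dx.
\end{align*}
By \eqref{eq:white}, $\E|Y^0|^2=(2s)^{-1}$. Hence, by Proposition \ref{prop:small}, the terms with $|x|>R$ or $\rho(\nu)>1-1/R$ have total trace at most $\vartheta P/2$ if $R$ is large.

In the remaining terms, $Y^0(\nu+x)=(g_{k(\nu+x)},\sg e^{-i\omega\cdot(\nu+x)})$. Let $\vartheta_1>0$. By compactness we can assign to each $|x|\le R$ one of finitely many levels $l>R$ such that, for all the remaining $\nu$, the source $\sigma_k$ of level $l$ at $\nu$ satisfies
\begin{align*}
 \big\|\sg e^{-i\omega\cdot(\nu+x)}-(i\kappa_d\eps_lP_\nu^{1/2})^{-1}\gamma_k\big\|_{L^2(S)}\le\vartheta_1.
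\end{align*}
By \eqref{eq:white}, the errors of this approximation contribute a trace at most $C\vartheta_1^2P/s$, which is below $\vartheta P/2$ for small $\vartheta_1$. For the main terms, \eqref{eq:between}, \eqref{eq:slab} and Schur's test give
\begin{align*}
 \sum_\nu|(g_{k(\nu+x)},\gamma_k)|^2\le2\|\phi\|^2+C_R\|f\|^2\le C_{s,R}\,\sm_s.
\end{align*}
So $|q(W)|$ is bounded by $C_{s,\vartheta}\sm_s$ plus a non-negative form of trace at most $\vartheta P$. This proves \eqref{eq:UI}.

{\bf Step 3.} We compare $e$ with $e'$. The space $\cX$, the function $W$ and the quantity $\|g_0\|^2+\|g_m\|^2=2\|g\|^2+\frac12\|\sum f_k\gamma_k\|^2$ do not depend on the direction. Hence
\begin{align}\label{eq:norms}
 \sm'_{s'}\le\sm_s+s'^2\|\phi'\|^2,\quad0<s'\le s.
\end{align}
We estimate $\E\|\phi'\|^2$, keeping the labels of the sources. We have $Y'-Y=\sum f_k(w_k-w_k')$. The difference $w_k-w_k'$ depends only on $\varphi(D)\sigma_k$, so Lemma \ref{lem:decay} gives $\E|Y'(x)|^2\le C_s$. By \eqref{eq:between} and \eqref{eq:slab} for $e'$, the functions $U_k=\cE(\sg'g_k^{\circ\prime})$ satisfy $\E|U_k(x)|^2\le C_s\langle x-x_k\rangle^{2d+2}$. Moreover $\phi_k'=\int U_k\bar\Psi_k$, where $\hat\Psi_k=i\kappa_d\sgn(\eta\cdot e')\varphi\hat\sigma_k$. Owing to the factor $\Pi$, we have $|\Psi_k(x)|\le Cp_k^{1/2}\langle x-x_k\rangle^{-2d-2}$. Thus $\E\|\phi'\|^2\le C_sP$.

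By \eqref{eq:norms}, $\sm'_{s'}\le(1+s')\sm_s$ therefore holds on a subspace of codimension at most $C_ss'P$. Let $\cY$ be its intersection with $\cX_+=\{W|_\Omega\in\cS_+\}$, and let $\E'$ be the trace for $\sm'_{s'}$. As $q(W)\ge0$ on $\cX_+$, the min-max principle gives
\begin{align*}
 \E_\cY q(W)\le(1+s')\E'_\cY q(W)\le(1+s')\E'_{\cX_+}q(W).
\end{align*}
The space $\cX_+$ has codimension $o(P)$, and $|\Sigma'|\le CP$ by \eqref{eq:local}. Applying \eqref{eq:trace} and \eqref{eq:UI} on both sides, we find
\begin{align*}
 \limsup_{j\to\infty}\frac{\Sigma-\Sigma'}P\le Cs+\vartheta+C_{s,\vartheta}\,s'.
\end{align*}
Let $s'\to0$, and then $\vartheta,s\to0$. By symmetry $\Sigma-\Sigma'=o(P)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mid}]
Let $a$ be smooth. Apply Lemma \ref{lem:trace} with the sources of level $0$ placed at those $\nu$ with $\rho(\nu)\le1-\delta$ for which $\sd(\Pi ae^{-i\omega\cdot\nu})$ has a prescribed sign. By \eqref{eq:dbound} and Proposition \ref{prop:small}, the approximation of $a$, the higher levels and the points with $\rho(\nu)>1-\delta$ cause errors which are arbitrarily small multiples of $P$ if $\theta$, the $\eps_l$ and $\delta$ are small. Hence
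\begin{align}\label{eq:dsmall}
 \sum_\nu P_\nu|\sd(\Pi ae^{-i\omega\cdot\nu})|=o(P).
\end{align}

Let $0<|\eta_0|<2$ and write $\eta_0=\omega_2-\omega_1$ with $\omega_1,\omega_2\in S$. Choose $e$ parallel to $\omega_1+\omega_2$ and $e'$ parallel to $\eta_0$. Then $\Pi(\omega_l)\ne0$, $\sg(\omega_1)=\sg(\omega_2)$ and $\sg'(\omega_1)=-\sg'(\omega_2)$. Let $h_l\ge0$ be smooth, supported close to $\omega_l$ and positive at $\omega_l$. Then $h_l$ is divisible by $\Pi$, and $\sd(h_1e^{-i\omega\cdot x},h_2e^{-i\omega\cdot x})=(\Psi*\chi)(x)$ with
\begin{align*}
 \Psi(x)=2\iint(\omega\cdot\omega'-1)h_1(\omega)h_2(\omega')e^{i(\omega'-\omega)\cdot x}d\omega\,d\omega'.
\end{align*}
The map $(\omega,\omega')\mapsto\omega'-\omega$ is a submersion near $(\omega_1,\omega_2)$. Therefore $\hat\Psi\in C_0^\infty(\R^d\setminus\{0\})$ and $\hat\Psi(\eta_0)\ne0$. Polarizing \eqref{eq:dsmall} gives $\sum_\nu P_\nu|(\Psi*\chi)(\nu+x)|=o(P)$ for each $x$. By Lemma \ref{lem:geom} and dominated convergence,
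\begin{align*}
 \|\Psi*\chi\|^2\le C\int\beta\,|\Psi*\chi|=o(P).
\end{align*}
This is the claim for a neighborhood of $\eta_0$, and compactness of $U$ completes the proof.
\end{proof}

\section{Fine structures}\label{sec:fine}

It remains to exclude that $P$ is carried by the frequencies $|\eta|\ge2$ of $\chi$. We use the Logvinenko--Sereda theorem, see \cite{K01}: if $|F\cap B(x,R)|\ge1/R$ for all $x\in\R^d$, then $\|f\|\le C_{d,R}\|f\|_{L^2(F)}$ for all $f\in L^2(\R^d)$ with $\supp\hat f\subset\overline{B(0,2)}$.

\begin{proposition}\label{prop:none}
No sequence of domains satisfies \eqref{eq:H}.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:mid} and Lemma \ref{lem:geom}, $\int_{|\eta|<r}|\eta|^2|\hat\chi|^2=o(P)$ for each $r<2$. By Proposition \ref{prop:small}, half of $P$ comes from cubes with $\rho(\nu)$ bounded away from $1$. By \eqref{eq:thick} and \eqref{eq:thin}, $\rho$ is then bounded away from $1$ on $B(\nu,d+1)$, and $P_\nu\le C|\Omega\cap B(\nu,d+1)|$. So there is $\delta\in(0,1)$ with
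\begin{align*}
 |\Omega\cap\{\rho\le1-\delta\}|\ge cP.
\end{align*}
Let $\zeta$ be a fixed smooth function of $\rho$ with values in $[0,1]$, equal to $1$ for $\rho\le1-\delta$ and to $0$ for $\rho\ge1-\delta/2$. Put $\chi_1=\zeta^2\chi$ and $\Omega'=\Omega\cap\{\rho<1-\delta/4\}$. Then
\begin{align}\label{eq:zeta}
 \|\nabla\zeta\|^2+\|\Delta\zeta\|^2=o(P),\qquad|\Omega'\cap Q_\nu|\le C\beta(\nu),\qquad\beta\ge c\text{ on }\supp\nabla\zeta,
\end{align}
where the last two bounds come from Lemma \ref{lem:geom}. In particular, $|\Omega'|\le CP$. For Schwartz functions $\Psi$ we have $\|\Psi*\chi_1-\zeta^2(\Psi*\chi)\|\le C_\Psi\|\nabla\zeta\|$. This gives $\|\chi_1-\Phi*\chi_1\|^2\ge cP$ and, for each $0<r<2$,
\begin{align}\label{eq:high}
 \int_{|\eta|<r}|\eta|^2|\hat\chi_1|^2=o(P),\qquad\text{hence}\qquad\int_{|\eta|\ge r}|\hat\chi_1|^2\ge cP
\end{align}
with $c$ independent of $r$.

{\bf Step 1.} We construct solutions in $\Omega'$. By \eqref{eq:thick}, the Logvinenko--Sereda theorem applies to $F=\R^d\setminus\Omega'$. By duality, each $f\in L^2(\Omega')$ has an extension $\tilde f\in L^2(\R^d)$, linear in $f$ and of comparable norm, whose Fourier transform vanishes on $B(0,2)$. Thus $Jf=L^{-1}\tilde f$ satisfies $LJf=f$ in $\Omega'$ and $\|Jf\|_{H^1}\le C\|f\|$.

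Let $q_1(u,v)=\int\chi_1(\nabla u\cdot\nabla\bar v-u\bar v)$ and $Au=-\diver(\chi_1\nabla u)-\chi_1u$. Let $\eps,z,\tau\in(0,1)$, and let $\pi$ be the normalized Lebesgue measure on $\{1-\tau<|\xi|<1\}$. On $\cX=L^2(\pi)$ consider the families
\begin{align*}
 u=\int g(\xi)e^{i\xi\cdot x}d\pi(\xi),\qquad v=(L-i\eps)^{-1}Au.
\end{align*}
For expressions depending only on $u|_\Omega$, the trace is the average over $u=e^{i\xi\cdot x}$. For this $u$ we have $\widehat{Au}(\xi+\eta)=(\xi\cdot\eta+|\xi|^2-1)\hat\chi_1(\eta)$. Hence $\E q_1(u)\le0$ and $\E\|v\|_{H^1}^2\le C_\eps P$. With $p=|\eta|^2+2\omega\cdot\eta$,
\begin{align*}
 \Real\E q_1(u,v)&=(2\pi)^{-d}\int|\hat\chi_1(\eta)|^2\int_S\frac{(\omega\cdot\eta)^2p}{p^2+\eps^2}\,d\omega\,d\eta+O_\eps(\tau P),\\
 \E\|\eps v\|^2&=(2\pi)^{-d}\int|\hat\chi_1(\eta)|^2\int_S\frac{(\omega\cdot\eta)^2\eps^2}{p^2+\eps^2}\,d\omega\,d\eta+O_\eps(\tau P).
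\end{align*}
The first inner integral is continuous in $\eta$ and $O_\eps(|\eta|^2)$. For $|\eta|\ge2$ we have $p\ge0$, and it is bounded below by a positive constant independent of $\eps$. The second inner integral tends to $0$ uniformly in $\eta$ as $\eps\to0$, because $d\ge2$. By \eqref{eq:high}, for $\tau\le\tau(\eps)$,
\begin{align*}
 \Real\E q_1(u,v)\ge c_1P,\qquad\E\|\eps v\|^2\le\theta(\eps)^2P,
\end{align*}
where $c_1>0$ is independent of $\eps$, and $\theta(\eps)\to0$ as $\eps\to0$. Now
\begin{align*}
 Z=u-zv-J\big(L(u-zv)|_{\Omega'}\big)
\end{align*}
solves $LZ=0$ in $\Omega'$. Since $Lv=i\eps v+\zeta^2Lu-\nabla\zeta^2\cdot\nabla u$ in $\Omega$, we obtain
\begin{align*}
 \E q_1(Z)\le\big(-2c_1z+Cz\theta(\eps)+C_\eps(z^2+\tau)+o(1)\big)P.
\end{align*}
Choosing $\eps$, $z$ and $\tau$ small, in this order, we achieve $\E q_1(Z)\le-c_2P$ with $c_2>0$. These parameters are now fixed. The map $Z:\cX\to H^1(\R^d)$ is bounded uniformly in $j$, and $\E\|Z-u\|_{H^1}^2+\E\|Z\|^2_{H^1(\Omega')}\le CP$.

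{\bf Step 2.} We pass to $\Omega$. There we have $L(\zeta Z)=f$, where $f=-2\diver(Z\nabla\zeta)+Z\Delta\zeta$. Splitting $Z$ at a frequency $R>1$ gives
\begin{align*}
 \E\|hZ\|^2\le CR^d\|h\|^2+CR^{-2}\|h\|_\infty^2P
\end{align*}
for bounded $h\in L^2(\R^d)$. So \eqref{eq:zeta} implies $\E\|Z\nabla\zeta\|_{1/\beta}^2+\E\|Z\Delta\zeta\|_{1/\beta}^2=o(P)$. Put
\begin{align*}
 w_0=\cR_\varphi f,\qquad w_1=(1-\varphi)(D)L^{-1}f,\qquad W=\zeta Z-w_0-w_1.
\end{align*}
Then $LW=0$ in $\Omega$. By Lemmas \ref{lem:index} and \ref{lem:remove}, there is $\cY$ of codimension $o(P)$ on which $q(W)\ge0$ and
\begin{align*}
 \E_\cY\big(\|w_0\|_\beta^2+\|Lw_0\|_{1/\beta}^2+\|w_1\|_{H^1}^2\big)=o(P).
\end{align*}
We bound $q(w_0+w_1)$ by \eqref{eq:qbound}. The mixed terms in $q(W)$ are integrals over $\Omega'$, and $\|w_0\|_{H^1(\Omega')}\le C\|w_0\|_\beta$ by \eqref{eq:zeta} and \eqref{eq:Bernstein}. Since $Z$ is uniformly bounded, it follows that
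\begin{align*}
 0\le\E_\cY q(W)=\E_\cY q_1(Z)+o(P)=\E q_1(Z)+o(P)\le-c_2P+o(P),
\end{align*}
a contradiction.
\end{proof}

\section{Dirichlet-Neumann eigenvalue inequalities on arbitrary domains}\label{sec:main}

We are now in a position to state and prove our main result.

\begin{theorem}\label{thm:main}
For each $d\ge2$ there is $c_d>0$ with the following property. If $\Omega\subset\R^d$ is a bounded domain such that $H^1(\Omega)$ is compactly embedded in $L^2(\Omega)$, then
\begin{align}\label{eq:count}
 n(\lambda)\ge c_dP(\lambda)\qquad\text{and}\qquad n(\lambda)\ge c_d|\Omega|^{1-1/d}\lambda^{(d-1)/2}
\end{align}
for all $\lambda>0$, and
\begin{align*}
 \mu_{k+\lceil c_dk^{1-1/d}\rceil}<\lambda_k
\end{align*}
for all $k\in\N$.
\end{theorem}

\begin{proof}
Scale to $\lambda=1$. The first inequality in \eqref{eq:count} is Proposition \ref{prop:none}. By the Riesz rearrangement inequality, balls minimize $P$ among sets of given volume, so $P\ge c|\Omega|^{1-1/d}$ if $|\Omega|\ge1$. For $|\Omega|<1$ we use $n\ge1$. This proves \eqref{eq:count}. Finally, $\mu_{k+n(\lambda_k)}<\lambda_k$ by the definition of $n$, and $|\Omega|\lambda_k^{d/2}\ge ck$ with $c=c(d)>0$ by the Li--Yau inequality \cite{LY83}.
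\end{proof}

For convex domains the actual perimeter appears. For $d=2$, the following corollary and the Li--Yau inequality prove \cite[Conjecture 2]{FG}.

\begin{corollary}
If $\Omega$ is bounded and convex, then $n(\lambda)\ge c_d'|\partial\Omega|\lambda^{(d-1)/2}$ for all $\lambda\ge\lambda_1$, where $c_d'>0$ depends only on $d$.
\end{corollary}

\begin{proof}
Let $\lambda=1$ and $0<|h|<1$. The length of the chords parallel to $h$ is a concave function on the projection $\Omega_h$ of $\Omega$ onto $h^\perp$. Its supremum is at least $\pi$, because $\lambda_1\le1$. It therefore exceeds $1$ on a set of measure at least $2^{1-d}|\Omega_h|$, and so $|\Omega\setminus(\Omega+h)|\ge2^{1-d}|h||\Omega_h|$. Integration in $h$ and Cauchy's surface area formula give $P\ge c|\partial\Omega|$.
\end{proof}

Theorem \ref{thm:main} says nothing about the size of $c_d$. In high dimensions this is remedied by an independent argument. It uses the form $q$ on superpositions of plane waves, as in \cite{SF10}, the first step of \cite{F26a}, and the splitting from Tomas' restriction theorem \cite{T75}.

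\begin{theorem}\label{thm:high}
For each $b\in(1,e/2)$ there is $d_0$ such that
\begin{align*}
 \mu_{k+\lceil b^d\rceil}<\lambda_k
\end{align*}
for all $d\ge d_0$, all $k\in\N$ and all domains $\Omega\subset\R^d$ as in Theorem \ref{thm:main}.
\end{theorem}

\begin{proof}
In this proof $d$ is large and constants are independent of $d$. Scale to $\lambda_k=1$; we must show $n\ge b^d$. Let $B$ be the unit ball and $W=(2\pi)^{-d}|B||\Omega|$. The Faber--Krahn inequality gives $|\Omega|\ge|B|j^d$, where $j>d/2-1$ is the first positive zero of $J_{d/2-1}$. By Stirling's formula,
\begin{align}\label{eq:FK}
 W\ge cd^{-1}(e/2)^d.
\end{align}
Kr\"oger's inequality \cite{K92} states that $\#\{l:\mu_l<1\}\ge2W/(d+2)$. If $n\ge W/(d+2)$, we are done. We may thus assume that $\#\{l:\lambda_l\le1\}\ge W/(d+2)$.

Let $F=W\hat\chi/|\Omega|$, so that $|F|\le W$ and $\int|F|^2=W|B|$. Let $G$ and $K$ be the operators in $L^2(S)$ with kernels $F(\omega-\omega')$ and $-\frac12|\omega-\omega'|^2F(\omega-\omega')$. Their forms are $\int_\Omega|\cE g|^2$ and $q(\cE g)$, multiplied by $W/|\Omega|$. Hence $G\ge0$ and $K\ge-G$, and by Lemma \ref{lem:index}, $K$ has at most $n$ negative eigenvalues. Thus
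\begin{align}\label{eq:KG}
 \frac12\iint|\omega-\omega'|^2|F(\omega-\omega')|^2d\omega\,d\omega'=-\tr KG\le n\|G\|^2.
\end{align}

We first bound the left-hand side from below. Let $r=1+1/d$ and $Q=1_{rB}(D)$. A normalized Dirichlet eigenfunction $u$ with eigenvalue at most $1$ satisfies $(Qu,u)\ge1-r^{-2}$. The lens $rB\cap(rB+\eta)$ lies in a ball of radius $(r^2-|\eta|^2/4)^{1/2}$. Therefore
\begin{align*}
 cd^{-3}W\le\|\chi Q\chi\|_{\mathfrak S_2}^2\le\frac1{|B|}\int|F(\eta)|^2\big(r^2-|\eta|^2/4\big)_+^{d/2}d\eta.
\end{align*}
The region $|\eta|>1$ contributes at most $(r^2-1/4)^{d/2}W$, which is negligible. The distribution of $\omega-\omega'$ has the density
\begin{align*}
 \frac{|S^{d-2}|}{|S^{d-1}|^2}\,|\eta|^{-1}\big(1-|\eta|^2/4\big)_+^{(d-3)/2},
\end{align*}
which is at least $c(d|B|)^{-1}(r^2-|\eta|^2/4)^{d/2}$ for $|\eta|\le1$. So $\iint|F(\omega-\omega')|^2\ge c_0d^{-4}W$. The pairs with $|\omega-\omega'|<\delta$ contribute at most $\delta^{d-1}W^2$ to this integral. Choosing $\delta^{d-1}=c_0/(2d^4W)$ we get
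\begin{align}\label{eq:lower}
 -\tr KG\ge cd^{-4}W^{1-2/(d-1)}.
\end{align}

Next, $\|G\|$ is the norm of the operator in $L^2(\Omega)$ with kernel $W|\Omega|^{-1}\mathcal J(|x-y|)$, where
\begin{align*}
 \mathcal J(\varrho)=\frac{|S^{d-2}|}{|S^{d-1}|}\int_{-1}^1e^{i\varrho t}(1-t^2)^{(d-3)/2}dt.
\end{align*}
Fix $m\in\N$. For $d\ge2m+3$, integration by parts gives $|(\varrho\,\partial_\varrho)^m\mathcal J|\le C_md^{m+1}$. Take a bounded function $\vartheta$ on $[0,1]$ with integral one and vanishing moments of orders $1,\dots,m-1$, and put $\mathcal J_\eps(\varrho)=\int_0^1\vartheta(s)\mathcal J(e^{\eps s}\varrho)\,ds$. By Taylor's formula, $|\mathcal J-\mathcal J_\eps|\le C_md^{m+1}\eps^m$. Convolution with $W|\Omega|^{-1}\mathcal J_\eps$ is a Fourier multiplier bounded by $C_m/\eps$. With $\eps=W^{-1/(m+1)}$ we find
\begin{align*}
 \|G\|\le C_m\big(\eps^{-1}+d^{m+1}\eps^mW\big)\le C_md^{m+1}W^{1/(m+1)}.
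\end{align*}
Together with \eqref{eq:KG} and \eqref{eq:lower} this yields
\begin{align*}
 n\ge c_md^{-2m-6}W^{1-\frac2{d-1}-\frac2{m+1}}.
\end{align*}
By \eqref{eq:FK}, the right-hand side exceeds $b^d$ if first $m$ and then $d$ are large.
\end{proof}

In combination with \eqref{eq:FF} for $d<d_0$, Theorem \ref{thm:high} proves \cite[Conjecture 1.5]{F26a}. The two theorems have the following consequence for the inequality of Levine and Weinberger.

\begin{corollary}\label{cor:LW}
There is an absolute constant $k_0$ such that
\begin{align*}
 \mu_{k+d}<\lambda_k
\end{align*}
for all domains $\Omega\subset\R^d$ as in Theorem \ref{thm:main}, whenever $k+d\ge k_0$.
\end{corollary}

\begin{proof}
Theorem \ref{thm:high} covers all $k$ in all sufficiently large dimensions. In each of the finitely many other dimensions, Theorem \ref{thm:main} covers all $k$ with $c_dk^{1-1/d}\ge d$.
\end{proof}

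\begin{remark}
As Theorem \ref{thm:main} is proved by contradiction, we obtain no values for $c_d$ or $k_0$. In particular, for small $k$ our results do not contain those of \cite{R23,R26}, and they leave open whether $\mu_{k+2}\le\lambda_k$ holds on multiply connected planar domains for a finite range of indices $k\ge2$.
\end{remark}

We close by showing that neither order of growth can be improved.

\begin{example}
Let $\Omega=(0,\pi)^d$. The Dirichlet and Neumann eigenvalues are the numbers $|\nu|^2$ with $\nu\in\N^d$ and $\nu\in\N_0^d$, respectively. Counting the lattice points with a vanishing coordinate, we see that $\mu_{k+m}\le\lambda_k$ forces $m\le d(1+\sqrt{\lambda_k})^{d-1}\le C_dk^{1-1/d}$ whenever $\lambda_k<\lambda_{k+1}$. Thus the exponent in Theorem \ref{thm:main} is optimal. For $k=1$, the shift on cubes and balls grows only exponentially in $d$, see \cite[Theorems 1.6 and 1.7]{F26a}. We do not claim that the base $e/2$ in Theorem \ref{thm:high} is optimal.
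\end{example}

\end{document}
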